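# The stochastic Cahn–Hilliard equation with singular potential and thermal noise: entropic repulsion, freezing and the critical limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the pure and viscous Cahn–Hilliard equations on the torus in dimensions two and three, with a logarithmic or double-obstacle potential, reflection at the pure phases, and conservative space-time white noise. The equation is set on a lattice, and its continuum limit is determined in every regime in which the fluctuations at a single site vanish. In general the limit is not the Cahn–Hilliard equation with the original potential. The pure phases move from $\pm1$ to $\pm(1-a)$, with $a$ explicit, and beyond a sharp threshold the solution freezes at its mean. In dimension two we also resolve the threshold. There the fluctuations converge to a nonlinear stochastic Cahn–Hilliard equation in which critical Gaussian multiplicative chaos replaces the reflection. We prove that this equation has a unique strong energy solution and identify its vanishing viscosity limit.

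**AMS Subject Classification:** 35K25, 35R60, 60H15, 60G60, 82C24.

**Key words and phrases:** stochastic Cahn–Hilliard equation, singular potential, space-time white noise, reflection, entropic repulsion, vanishing viscosity.

## 1. Introduction

Phase separation in a binary mixture under thermal agitation is described by
$$d(u-\varepsilon\Delta u)-\Delta w\,dt=\sigma B\,dW,\qquad w\in-\Delta u+\partial F(u),\tag{1.1}$$
where $\varepsilon\ge0$ is the viscosity and $W$ is a cylindrical Wiener process. Physics prescribes both $F$ and $B$. The potential is $+\infty$ outside $[-1,1]$, the standard examples being
$$F(r)=\tfrac\theta2\big[(1+r)\log(1+r)+(1-r)\log(1-r)\big]-\tfrac{\theta_0}2r^2,\qquad F(r)=\tfrac{\theta_0}2(1-r^2).$$
The fluctuation–dissipation relation gives $B^2=-2\Delta(1-\varepsilon\Delta)$. For $\varepsilon=0$ this is Cook's noise [Co], the divergence of a space-time white noise.

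To our knowledge, the two prescriptions have been combined only in dimension one. There the equation was solved, with reflection measures, by Debussche, Goudenège and Zambotti [DZ, Go, DG], and equations of this type are limits of lattice models with a wall [FO, Za]. In higher dimension one of the two is given up. Scarpa [S1, S2] allows potentials of arbitrary growth, but needs them finite on the whole line and needs $B$ to be Hilbert–Schmidt. Singular potentials have been treated with spatially regular multiplicative noise [DGS, BM]. Cook's noise has been treated in dimension two for a renormalized quartic potential [RYZ]. The difficulty is that for $d\ge2$ the solution of the linear equation is a distribution, for which $|u|\le1$ has no meaning.

This paper keeps both prescriptions. We set (1.1) on a lattice of mesh $1/N$ and let $N\to\infty$. The variance of the linear field at one site is $\sigma^2v_N$, where $v_N$ is of order $\log N$ for $d=2$ and of order $N$ for $d=3$. One might expect to recover the deterministic equation whenever $\sigma^2v_N\to0$. We show that this is false, and that the relevant parameter is
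$$a=\lim 2\sigma\sqrt{v_N\log N}.$$
Let $\bar u$ be the mean of the solution.

* If $a<1-|\bar u|$, the limit is the Cahn–Hilliard equation with a double obstacle at $\pm(1-a)$.
* If $a\ge1-|\bar u|$, the limit is the constant $\bar u$, whatever the initial datum.
* If $d=2$, in a window around $a=1-|\bar u|$ the field $(u-\bar u)/\sigma$ converges to a nonlinear equation with Cook's noise. Its nonlinearity is built from the renormalized exponentials $e^{\pm\sqrt{8\pi}\phi}$.

Several earlier ideas enter. The height $2\sqrt{v_N\log N}$ comes from the equilibrium theory of entropic repulsion [BDZ, BDG], and the role of capacity is familiar from perforated domains [CM]. A related triviality result for the Allen–Cahn equation is in [HRW]. In the critical window we rely on the description of the extremes of the free field by Biskup and Louidor [BL1, BL2]. Second-order equations with a nonlinearity $e^{\alpha\phi}$ were solved for $\alpha^2<8\pi$ in [Ga, ORW, HKK]; our equation has $\alpha^2=8\pi$ and no maximum principle. We take the use of uniformly Lipschitz semigroups from [DZ, ASZ], the resolvent estimate from [KV], the notion of energy solution from [GJ, GPP], and the chaos criterion for strong solutions from [VK, LR].

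Section 2 contains the setting and the main results. Section 3 proves the macroscopic limit. Section 4 studies the Gibbs measures in the critical window. Section 5 proves well-posedness, convergence and the vanishing viscosity limit for the critical equation.

## 2. General setting and main results

Let $D:=\mathbb R^d/\mathbb Z^d$ with $d\in\{2,3\}$, and fix $T>0$. Let $(e_k)_{k\in\mathbb Z^d\setminus\{0\}}$ be the real trigonometric orthonormal basis of mean-zero functions, so that $-\Delta e_k=\mu_ke_k$ and $|e_k|\le\sqrt2$. We write $\hat f_k$ for the coefficients of $f$, $\partial_k$ for the derivative in the direction $e_k$, and $H^{-1}$ for the mean-zero Sobolev space. The noise is $W=\sum_kW_ke_k$, with independent Brownian motions $W_k$ on a filtered probability space. We enlarge $\mathcal F_0$ when needed.

For odd $N$ let $D_N:=(N^{-1}\mathbb Z/\mathbb Z)^d$. It carries the scalar product $(f,g):=N^{-d}\sum_xf(x)g(x)$, the norm $\|\cdot\|$, and the nearest-neighbour operators $\nabla_N,\Delta_N$. The space $H_N$ of mean-zero lattice functions has the orthonormal basis $(e_k)_{|k|_\infty<N/2}$. The eigenvalues of $-\Delta_N$ satisfy $\mu_k^N\asymp|k|^2$ and $\mu_k^N\to\mu_k$. Lattice functions are identified with trigonometric polynomials, but nonlinear expressions are evaluated on $D_N$.

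Given independent standard Gaussian variables $Z_k$, the free fields are
$$h:=\sum_k\mu_k^{-1/2}Z_ke_k,\qquad h_N:=\sum_{|k|_\infty<N/2}(\mu_k^N)^{-1/2}Z_ke_k,$$
with laws $\gamma$ and $\gamma_N$. Set
$$v_N:=\mathbb E\,h_N(x)^2,\qquad \ell_N:=2\sqrt{v_N\log N}.$$
Then $v_N\sim\frac1{2\pi}\log N$ if $d=2$, and $v_N\sim \mathsf gN$ if $d=3$, where $\mathsf g:=(-\Delta_{\mathbb Z^3})^{-1}(0,0)$.

We make the following hypotheses.

* **(H1)** $F:[-1,1]\to\mathbb R$ is continuous, and $\widehat\beta(r):=F(r)+c_0r^2/2$ is convex for some $c_0\ge0$. We set $\widehat\beta:=+\infty$ outside $[-1,1]$ and $\beta:=\partial\widehat\beta$.
* **(H2)** $\varepsilon_N\in[0,1]$ and $\varepsilon_N\to\varepsilon$. The datum $u_N(0)$ is $\mathcal F_0$-measurable, takes values in $[-1,1]$, and has a deterministic mean $\bar u_N\to\bar u\in(-1,1)$.
* **(H3)** $\sigma_N>0$, $\sigma_N^2v_N\to0$ and $\sigma_N\ell_N\to a\in[0,+\infty]$.

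Let $A_N:=-\Delta_N(1-\varepsilon_N\Delta_N)^{-1}$, with eigenvalues $A_k^N$, and put $\|f\|_*^2:=(A_N^{-1}f,f)$ on $H_N$. The lattice version of (1.1) is
$$du_N=A_N\big[(\Delta_Nu_N+c_0u_N)\,dt-d\zeta\big]+\sigma_N\sqrt{2A_N}\,dW.\tag{2.1}$$
Here $u_N$ takes values in $[-1,1]$, and $\zeta$ is continuous and of bounded variation. The inclusion $d\zeta\in\beta(u_N)\,dt$, which contains the reflection, means that
$$(u_N-y,d\zeta)\ge(\widehat\beta(u_N)-\widehat\beta(y),1)\,dt\tag{2.2}$$
for every continuous $y$ with values in $[-1,1]$ and mean $\bar u_N$. This problem has a unique strong solution [Ce, PR].

Define
$$\phi_N:=\frac{u_N-\bar u_N}{\sigma_N},\qquad L_N^\pm:=\frac{1\mp\bar u_N}{\sigma_N},\qquad\mathcal K_N:=\{f\in H_N:-L_N^-\le f\le L_N^+\}.$$
Put $U_N(f):=\sigma_N^{-2}(F(\bar u_N+\sigma_Nf),1)$ on $\mathcal K_N$ and $U_N:=+\infty$ elsewhere. Then $\phi_N$ is reversible for $\nu_N\propto e^{-U_N}\gamma_N$. It is the diffusion associated with the Dirichlet form $\mathcal E_N(G):=\int|\mathsf D_NG|^2d\nu_N$, where $\mathsf D_NG:=(\sqrt{A_k^N}\,\partial_kG)_k$; see [ASZ, FOT]. We denote its generator by $\mathcal L_N$.

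For $f\in H_N$ we have
$$\|f\|_{H^{-1}}\lesssim\|f\|_*\lesssim\|f\|,\qquad c_0\|f\|^2\le\tfrac12\|\nabla_Nf\|^2+\tfrac12c_0^2\|f\|_*^2.\tag{2.3}$$
By monotonicity, two solutions driven by $W$ and $W+\int_0^\cdot g$ therefore satisfy
$$\|\phi_N(t)-\phi_N'(t)\|_*\le e^{c_0^2t}\Big(\|\phi_N(0)-\phi'_N(0)\|_*+\sqrt2\int_0^t\|g\|\Big).\tag{2.4}$$

For $a<1-|\bar u|$, let $\widehat\beta_a$ equal $\widehat\beta$ on $[-1+a,1-a]$ and $+\infty$ elsewhere. Consider the deterministic problem
$$\partial_t(u-\varepsilon\Delta u)=\Delta(-\Delta u+\xi-c_0u),\qquad\xi\in\partial\widehat\beta_a(u),\qquad u(0)=u_0.\tag{2.5}$$
Let $u_0\in H^1(D)$ have mean $\bar u$ and satisfy $|u_0|\le1-a$. By the classical theory [KNP, CGS], (2.5) has a global solution with $u\in C([0,T];L^2)\cap L^2(0,T;H^2)$ and $\xi\in L^2((0,T)\times D)$, and $u$ is unique.

**Theorem 2.1 (Macroscopic limit).** *Assume (H1)–(H3).*

*(i) Let $a<1-|\bar u|$. For arbitrary initial data,*
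$$\mathbb E\int_0^T\big\|(|u_N|-1+a)_+\big\|^2\,dt\to0.\tag{2.6}$$
*If moreover $u_N(0)\to u_0$ in $L^2(\Omega\times D)$, with $u_0$ as above, then $u_N$ converges in $L^2(\Omega\times(0,T)\times D)$ to the solution of (2.5).*

*(ii) Let $a\ge1-|\bar u|$. For arbitrary initial data, $u_N\to\bar u$ in $L^2(\Omega\times(0,T)\times D)$.*

**Remark 2.2.** The equation with the original potential is thus the limit for all data if and only if $a=0$. Indeed, if $a>0$, its solution starting from a nonconstant smooth datum with $\max u_0>1-a$ is incompatible with (2.6) or with (ii) for small times. Even for the logarithmic potential, the limit for $0<a<1-|\bar u|$ is an obstacle problem.

We turn to the threshold for $d=2$. Set
$$\alpha:=\sqrt{8\pi},\qquad m_N:=\sqrt{2/\pi}\,\big(\log N-\tfrac38\log\log N\big).$$
Let $\phi_\delta$ be the convolution of $\phi$ with a fixed nonnegative radial mollifier at scale $\delta$. The critical chaos measures
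$$M^\pm(\phi):=\lim_{\delta\to0}\sqrt{\log(1/\delta)}\;\delta^2e^{\pm\alpha\phi_\delta(x)}\,dx$$
exist in $\gamma$-probability. They are finite, nonatomic and of full support, and they almost surely do not charge a given Lebesgue-null set [DRSV, Po]. For smooth $g$ one has $M^\pm(\phi+g)=e^{\pm\alpha g}M^\pm(\phi)$.

* **(H4)** $d=2$, $F\in C^5(-1,1)$, and $L_N^\pm-m_N\to s_\pm\in(-\infty,+\infty]$, with $s_+,s_-$ not both infinite.

Under (H4), hypothesis (H3) holds with $a=1-|\bar u|$. Put $\kappa:=F''(\bar u)$ and $\lambda_\pm:=c_*e^{-\alpha s_\pm}$, where $c_*$ is the constant of Theorem 4.1. The limit equation is
$$d(\phi-\varepsilon\Delta\phi)-\Delta w\,dt=B\,dW,\qquad w=-\Delta\phi+\kappa\phi+\alpha\lambda_+M^+(\phi)-\alpha\lambda_-M^-(\phi).\tag{2.7}$$
Every $\kappa\in\mathbb R$ and every pair $\lambda_\pm\ge0$ with $\lambda_++\lambda_->0$ arise in this way, already for quadratic $F$.

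Write $b_k(\phi):=\langle w,e_k\rangle$ and $A_k:=\mu_k/(1+\varepsilon\mu_k)$. Define
$$\mathcal Q(\phi):=\sum_k(\hat\phi_k^2-\mu_k^{-1}),\qquad\Theta(\phi):=e^{-\lambda_+M^+(\phi)(D)-\lambda_-M^-(\phi)(D)},\qquad\nu\propto e^{-\kappa\mathcal Q/2}\,\Theta\,\gamma.$$
Let $\mathcal C$ be the set of smooth functions of finitely many coefficients whose derivatives of positive order are bounded, and let $\mathsf DG:=(\sqrt{A_k}\,\partial_kG)_k$.

In Section 4 we show that $\nu$ is a probability measure, that $b_k\in L^2(\nu)$, and that $\int\partial_kG\,d\nu=\int Gb_k\,d\nu$. Hence $\mathcal E(G):=\int|\mathsf DG|^2d\nu$ is closable on $\mathcal C$. Its closure has a semigroup $P_t$ and a generator $\mathcal L$, with $\mathcal LG=\sum_kA_k(\partial_k^2G-b_k\partial_kG)$ on $\mathcal C$. We denote by $\|\cdot\|_{\mathcal E'}$ the norm dual to $(\mathcal E(G)+\|G\|^2_{L^2(\nu)})^{1/2}$.

**Definition 2.3 (Energy solution).** A continuous adapted $H^{-1}$-valued process $\phi$ is an energy solution of (2.7) if there is $C$ such that, for all $t\le T$:

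* **(E1)** the law of $\phi(t)$ is at most $C\nu$;
* **(E2)** $\mathbb E\,|\int_0^t\Psi(\phi(r))\,dr|\le C\|\Psi\|_{\mathcal E'}$ for all $\Psi\in L^2(\nu)$;
* **(E3)** $\hat\phi_k(t)=\hat\phi_k(0)-A_k\int_0^tb_k(\phi(r))\,dr+\sqrt{2A_k}\,W_k(t)$ for all $k$.

**Theorem 2.4 (Well-posedness).** *Let $\varepsilon\in[0,1]$, $\kappa\in\mathbb R$, $\lambda_\pm\ge0$ and $\lambda_++\lambda_->0$. For every $\mathcal F_0$-measurable $\phi_0$ whose law is at most a multiple of $\nu$, equation (2.7) has a pathwise unique energy solution starting from $\phi_0$. It is a measurable function of $(\phi_0,W)$. It is a Markov process with semigroup $P_t$, reversible for $\nu$.*

**Theorem 2.5 (Critical limit).** *Assume (H1), (H2) and (H4), and let $\phi_N(0)\to\phi_0$ in probability in $H^{-1}$.*

*(i) If the law of $\phi_N(0)$ is at most $C\nu_N$, then $\phi_N$ converges in probability in $C([0,T];H^{-1})$ to the energy solution starting from $\phi_0$.*

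*(ii) Let $\varepsilon_N=0$ and let the data be deterministic, with $\phi_0\in H^{-1}$ arbitrary. Then $\phi_N$ converges in the same sense to a process that depends only on $(\phi_0,W,\kappa,\lambda_\pm)$ and is Lipschitz in $\phi_0$. Its law at each positive time is absolutely continuous with respect to $\nu$, and it solves (2.7) on $[\tau,T]$ for every $\tau>0$.*

**Corollary 2.6 (Vanishing viscosity).** *For $\phi_0$ as in Theorem 2.4, the energy solutions converge in probability in $C([0,T];H^{-1})$, as $\varepsilon\searrow0$, to the energy solution of the pure equation.*

**Remark 2.7.** Part (ii) of Theorem 2.5 includes the homogeneous quench $u_N(0)\equiv\bar u_N$. The limit has no reflection term, and it has an invariant probability measure even when the homogeneous state is linearly unstable. We do not treat Neumann boundary conditions, the regime $\sigma_N^2v_N\not\to0$, or the critical window for $d=3$. Uniqueness for (2.7) is proved only among energy solutions.

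## 3. The macroscopic limit

In this section and in Lemma 4.3, "Lipschitz" refers to the norm $\|\nabla_N\cdot\|$, for which $\gamma_N$ is the standard Gaussian measure. The map $f\mapsto f(x)$ is $\sqrt{v_N}$-Lipschitz on $H_N$. By the Brascamp–Lieb inequality [BrL], a $C$-Lipschitz function has variance at most $C^2$ under $\gamma_N$ conditioned on a convex set. We write $\Phi$ for the standard normal distribution function; the Gaussian isoperimetric and concentration inequalities are in [Bo].

### 3.1. The free field between two walls

Fix $\eta\in(0,1)$ and let $R\subset D_N$ be a cube with $m:=\lfloor N^{(2-\eta/2)/d}\rfloor$ sites per side. The effective resistance between two sites of $R$ is at most $C\log m$. Hence $(\operatorname{osc}_Rf)^2$ is at most $C\log N$ times the sum of the squared increments of $f$ over the edges of $R$. Summing over translates gives
$$N^{-d}\sum_x\big(\operatorname{osc}_{x+R}f\big)^2\le CN^{-\eta/2}\log N\,\|\nabla_Nf\|^2.\tag{3.1}$$

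**Lemma 3.1.** *Let $L^\pm>0$ depend on $N$, with $v_N=o((L^\pm)^2)$. Let $\psi$ have the law $\gamma_N$ conditioned on $-L^-\le\psi\le L^+$. For large $N$, at least one of the following holds:*
$$\mathbb E\max_R\psi\ge(1-\eta)\min\{L^+,\ell_N\},\qquad\mathbb E\max_R(-\psi)\ge(1-\eta)L^-.$$

*Proof.* Suppose that both fail along a subsequence. Put $G(\psi):=\max\{\max_R\psi/L^+,\ \max_R(-\psi)/L^-\}$. By the variance bound, with probability tending to one,
$$G(\psi)\le1-\eta/2,\qquad\max_R\psi\le(1-\eta/2)\ell_N.\tag{3.2}$$

Let $V\subset H_N$ consist of the functions supported in $R$, and let $\gamma_V$ be its standard Gaussian measure. Write $\psi=f+\varphi$, with $f\in V$ and $\varphi$ orthogonal to $V$ in the Dirichlet product. Given $\varphi$, the law of $f$ is $\gamma_V$ conditioned on $G(f+\varphi)\le1$.

Define $x=x(\varphi)$ by $\Phi(x)=\gamma_V(G(\cdot+\varphi)\le1-\eta/2)$. The Lipschitz constant of $G$ tends to zero. By isoperimetry and (3.2), there are $r_N\to\infty$ such that, with probability tending to one,
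$$\Phi(x+r_N)\le\gamma_V(G(\cdot+\varphi)\le1)\le2\Phi(x).$$
The ratio $\Phi(x+r)/\Phi(x)$ decreases in $x$, and $\Phi(-1)<1/2$. Thus $x\ge-1$ for large $N$, and $\gamma_V(G(\cdot+\varphi)\le1)\to1$ in probability. Up to an error $o(1)$ in total variation, we may therefore take $f\sim\gamma_V$ independent of $\varphi$.

The field $f$ differs from the free field with zero boundary values on $R$ by a rank-one Gaussian field of size $O(\sqrt{v_N})$. The maximum of the zero-boundary field is asymptotic in probability to $\sqrt{2/\pi}\log m$ if $d=2$ [BDG], and to $\sqrt{2\mathsf gN\log m^3}$ if $d=3$ [CCH]. In both cases $\max_Rf\ge(1-\eta/4-o(1))\ell_N$.

Let $x^*$ be a maximizer of $f$; it is independent of $\varphi$. By translation invariance $\mathbb E\psi=0$, so $\mathbb E\varphi=0$, and the variance bound gives $\mathbb E\varphi(x^*)^2\le v_N=o(\ell_N^2)$. Hence $\max_R(f+\varphi)\ge(1-\eta/4-o(1))\ell_N$ in probability, which contradicts (3.2). ∎

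From now on $\psi$ denotes a stationary solution of
$$d\psi=A_N(\Delta_N\psi\,dt-d\zeta')+\sqrt{2A_N}\,dW,$$
reflected at walls $-L^-$ and $L^+$, and driven by the same noise as $u_N$. Thus $(\psi-f,d\zeta')\ge0$ for every continuous mean-zero $f$ between the walls. At each time $\psi$ has the law in Lemma 3.1. In particular,
$$\sigma_N^2\,\mathbb E\|\psi(t)\|^2\le\sigma_N^2v_N\to0.\tag{3.3}$$

**Lemma 3.2.** *If $L^+=L^-=L:=(1+2\eta)\ell_N$, then $\mathbb E\int_0^T(\psi,d\zeta')=o(\ell_N^2)$.*

*Proof.* Let $\Lambda(r):=\log\gamma_N(\|f\|_\infty\le r)$. Itô's formula for $\|\psi\|_*^2$ and stationarity give
$$\mathbb E\int_0^T(\psi,d\zeta')=T\big(\dim H_N-\mathbb E\|\nabla_N\psi\|^2\big)=TL\Lambda'(L).$$
The second equality follows by substituting $f=rg$ in the integral defining $\Lambda(r)$ and differentiating.

The function $\Lambda$ is nonpositive, and it is concave because $\gamma_N$ is log-concave. Therefore $L\Lambda'(L)\le-C_\eta\Lambda((1+\eta)\ell_N)$. Šidák's inequality [Si] states that $\gamma_N(\|f\|_\infty\le r)\ge\prod_x\gamma_N(|f(x)|\le r)$. It gives
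$$-\Lambda((1+\eta)\ell_N)\le CN^de^{-(1+\eta)^2\ell_N^2/(2v_N)}\le CN^{d-2-4\eta}=o(\ell_N^2).\qquad∎$$

### 3.2. The basic estimate

Let $v$ be a lattice function of class $C^1$ in time and of mean $\bar u_N$, such that $y:=v+\sigma_N\psi$ takes values in $[-1,1]$. The noise cancels in the equation for $z:=u_N-y$. Testing that equation with $A_N^{-1}z$ and using (2.2), we obtain
$$\begin{aligned}\tfrac12\|z(t)\|_*^2+\int_0^t\|\nabla_Nz\|^2\le{}&\tfrac12\|z(0)\|_*^2+\int_0^t(\widehat\beta(y)-\widehat\beta(u_N),1)\\&+\int_0^t(c_0u_N+\Delta_Nv-A_N^{-1}\partial_tv,\,z)+\sigma_N\int_0^t(z,d\zeta').\end{aligned}\tag{3.4}$$
We use two choices of walls.

* If $a<1-|\bar u|$, we take the walls of Lemma 3.2. Since $|z|\le2$, we have $(z,d\zeta')\le2L^{-1}(\psi,d\zeta')$. The last term of (3.4) then has expectation at most $o(1)$, uniformly in $t$.
* If $a\ge1-|\bar u|$, we take $L^\pm=L_N^\pm$ and $v=\bar u_N$. Then $z=\sigma_N(\phi_N-\psi)$, and the last term is nonpositive.

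### 3.3. The constraint and freezing

Take $v=\bar u_N$. In the first case this is admissible for large $N$ as soon as $|\bar u|+(1+2\eta)a<1$. The functions $u_N$, $y$, $\widehat\beta(u_N)$ and $\widehat\beta(y)$ are uniformly bounded, so (3.4) gives $\mathbb E\int_0^T\|\nabla_Nz\|^2\le C$. Evaluating $\pm u_N\le1$ at a maximizer of $\pm\psi$ in $x+R$, we get
$$\pm(\bar u_N+z(x))\le1-\sigma_N\max_{x+R}(\pm\psi)+\operatorname{osc}_{x+R}z.\tag{3.5}$$
By (3.1), the last term tends to zero in $L^2(\Omega\times(0,T)\times D_N)$.

Let $a<1-|\bar u|$. The law of $\psi$ is symmetric, so Lemma 3.1 gives $\mathbb E\max_R(\pm\psi)\ge(1-\eta)\ell_N$ for both signs. These maxima have variance at most $v_N$. Since $u_N=\bar u_N+z+\sigma_N\psi$, (3.3) and (3.5) yield
$$\limsup_N\mathbb E\int_0^T\big((|u_N|-1+a)_+,1\big)\le2T\eta a.$$
As $\eta$ is arbitrary and $u_N$ is bounded, (2.6) follows.

Let $a\ge1-|\bar u|$. Passing to subsequences and changing sign if necessary, assume $L_N^+\le L_N^-$. Then $\liminf\ell_N/L_N^+\ge1$. By Lemma 3.1, for one of the two signs,
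$$\sigma_N\,\mathbb E\big(L_N^\pm-\max_R(\pm\psi)\big)\le2\eta+o(1),$$
and the quantity in brackets is nonnegative. For that sign, (3.5) gives $\mathbb E\int_0^T((\pm z)_+,1)\le2T\eta+o(1)$. Since $z$ has mean zero, $(|z|,1)=2((\pm z)_+,1)$. Together with (3.3), this proves Theorem 2.1(ii).

### 3.4. The passage to the limit

Let $a<1-|\bar u|$, and let $(u,\xi)$ solve (2.5) on $[0,T+1]$. Let $J_\delta$ be a space-time mollifier that looks forward in time, and set
$$v:=\bar u+(1-\delta)(J_\delta u-\bar u),\qquad\chi:=(1-\delta)J_\delta\xi.$$
These functions are smooth, and $|v|\le1-a-c\delta$ with $c:=1-a-|\bar u|>0$. By linearity,
$$((-\Delta)^{-1}+\varepsilon)\partial_tv-\Delta v+\chi-c_0v\quad\text{is constant in space.}\tag{3.6}$$
The convex conjugate $\widehat\beta_a^*$ is Lipschitz, and $\xi\in\partial\widehat\beta_a(u)$. Hence
$$\omega(\delta):=\|v(0)-u_0\|_{L^2}^2+\int_0^T\!\!\int_D\big(\widehat\beta(v)+\widehat\beta_a^*(\chi)-v\chi\big)\to0\qquad\text{as }\delta\to0,$$
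and the integrand is nonnegative.

Fix $\delta$, and choose $\eta$ with $2\eta a<c\delta$. For large $N$ we can apply (3.4) to the restriction of $v$ to $D_N$, corrected by a constant $o(1)$ so that its mean is $\bar u_N$. By (3.6), the smoothness of $v$ and (3.3), the second integral on the right of (3.4) equals
$$\int_0^t\big[(\chi,z)+c_0\|z\|^2\big]+o(1).$$
Here and below, $o(1)$ is meant in $L^1(\Omega)$, uniformly in $t$.

Let $\tilde u_N$ be the truncation of $u_N$ to $[-1+a,1-a]$. By (2.6) and (3.3), both $u_N-\tilde u_N$ and $y-v$ tend to zero in $L^2$. Since $\widehat\beta$ is uniformly continuous on $[-1,1]$,
$$\int_0^t\big[(\chi,z)+(\widehat\beta(y)-\widehat\beta(u_N),1)\big]=\int_0^t\big(\chi\tilde u_N-\widehat\beta(\tilde u_N)+\widehat\beta(v)-\chi v,\,1\big)+o(1)\le\omega(\delta)+o(1).$$
Now (2.3) and Gronwall's lemma give $\limsup_N\mathbb E\int_0^T\|z\|^2\le C\omega(\delta)$, with $C$ independent of $\delta$. Letting $\delta\to0$ completes the proof of Theorem 2.1. ∎

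## 4. The Gibbs measures in the critical window

From now on we assume (H1), (H2) and (H4).

### 4.1. Preliminaries

For an open square $Q$, let $h_N^Q$ be the lattice free field with zero boundary values on $\{x\in D_N:\operatorname{dist}_\infty(x,Q^c)>1/N\}$. Let $h^Q$ be its continuum counterpart, and define $M^\pm(h^Q)$ as in Section 2.

**Theorem 4.1 (Biskup–Louidor).** *There is $c_*>0$, depending only on the mollifier, such that for every closed rectangle $S\subset Q$ and every $f\in C(S)$,*
$$\mathbb P\Big(\max_S(h_N^Q+f)\le m_N\Big)\to\mathbb E\exp\Big(-c_*\int_Se^{\alpha f}\,dM^+(h^Q)\Big).$$

This follows from the convergence of the extremal process and the identification of its intensity, [BL1, Theorems 2.1 and 2.9] and [BL2]. The field in those papers is twice ours. The equivalence of the constructions of critical chaos is reviewed in [Po]. By monotonicity, $f$ may be replaced on the left by any sequence $f_N\to f$ converging uniformly.

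Let $O$ be a finite union of disjoint open squares $Q_i$. Orthogonal decomposition in the Dirichlet product gives the Gibbs–Markov property
$$h_N=h_N^O+\varphi_N-\overline{h_N^O},\qquad h_N^O:=\sum_ih_N^{Q_i},\tag{4.1}$$
where the bar denotes the mean over the torus. The fields $h_N^{Q_i}$ and $\varphi_N$ are independent, and $\varphi_N$ is harmonic in the squares. The same decomposition holds for $h$.

Since $h_N$ and $h_N^O$ converge in law as distributions, so does $\varphi_N$. By interior estimates for harmonic functions, its linear interpolation converges in law to $\varphi$ locally uniformly in $O$. If the squares have side $1/n$, Poincaré's inequality shows that $\overline{h_N^O}$ and $\overline{h^O}$ have variance $O(n^{-2})$.

### 4.2. The effect of the walls

**Proposition 4.2.** *Let $g_N\in H_N$ converge uniformly to a trigonometric polynomial $g$. Then $\mathbb P(h_N+g_N\in\mathcal K_N)\to\mathbb E\,\Theta(h+g)$. Moreover, $1_{\mathcal K_N}(h_N)\to\Theta(h)$ weakly\* in $L^\infty(\Omega)$.*

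*Proof.* Cut $D$ into $n^2$ open squares $Q_i$ of side $1/n$. Let $S_i$ be the concentric closed squares of side $(1-\delta)/n$, and let $S$ be their union.

The set $D\setminus S$ is covered by finitely many rectangles that shrink to segments as $\delta\to0$, each lying inside a fixed open square. Apply (4.1) and Theorem 4.1 in these squares. Since the chaos does not charge a given segment, for every $t$
$$\lim_{\delta\to0}\limsup_N\mathbb P\Big(\max_{D\setminus S}|h_N|>m_N-t\Big)=0.\tag{4.2}$$

Put $\tilde h_N:=h_N^O+\varphi_N+g_N$ and $\tilde h:=h^O+\varphi+g$. For $r\in\mathbb R$ define $X_i^\pm:=\lambda_\pm e^{-\alpha r}M^\pm(\tilde h)(S_i)$ and
$$I_N(r):=\mathbb P(-L_N^--r\le\tilde h_N\le L_N^++r\text{ on }S),\qquad I(r):=\mathbb E\prod_ie^{-X_i^+-X_i^-}.$$
Let $p_{N,i}^\pm$ be the probability, given $\varphi_N$, that $\max_{S_i}(\pm\tilde h_N)>L_N^\pm+r$. By Theorem 4.1, these variables converge jointly in law to $p_i^\pm:=\mathbb E[1-e^{-X_i^\pm}\mid\varphi]$.

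Given $\varphi_N$, the squares are independent. The conditional probability that both walls are respected in $S_i$ lies between
$$(1-p_{N,i}^+-p_{N,i}^-)_+\qquad\text{and}\qquad(1-p_{N,i}^+)(1-p_{N,i}^-).$$
The lower bound is the union bound. The upper bound is Pitt's theorem [Pi]: increasing functions of Gaussian variables with nonnegative covariances are nonnegatively correlated.

The same bounds, with $p_i^\pm$, hold for $\mathbb E[e^{-X_i^+-X_i^-}\mid\varphi]$. Indeed, $X_i^\pm$ are limits in probability of monotone functions of such Gaussian variables. Hence $I(r)$ and all limit points of $I_N(r)$ lie between the expectations of the two products over $i$. By telescoping, these products differ by at most
$$\sum_ip_i^+p_i^-\prod_{j\ne i}(1-p_j^-)\le\max_ip_i^+.$$
Therefore
$$\limsup_N|I_N(r)-I(r)|\le\mathbb E\big[1-e^{-\max_iX_i^+}\big].$$
The right-hand side tends to zero as $n\to\infty$, uniformly in $\delta$, because $M^+(h)$ is nonatomic and $\overline{h^O}\to0$ in probability.

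For $r>0$, the probability $\mathbb P(h_N+g_N\in\mathcal K_N)$ lies between $I_N(-r)$ and $I_N(r)$, up to the probability in (4.2) and $\mathbb P(|\overline{h_N^O}|>r)$. Let $N\to\infty$, $\delta\to0$, $n\to\infty$ and $r\to0$, in this order. This proves the first assertion.

By the Cameron–Martin formula, it gives $\mathbb E[1_{\mathcal K_N}(h_N)Y]\to\mathbb E[\Theta(h)Y]$ for every $Y=\exp(\sum t_kZ_k)$ with a finite sum. These variables span a dense subspace of $L^1(\sigma(Z))$, which proves the second assertion. ∎

Applying the proposition with a single wall shows that $\max h_N-m_N$ converges in law to a variable with a continuous distribution function.

### 4.3. Uniform integrability

Let $V$ be a convex function with values in $(-\infty,+\infty]$ on a finite-dimensional Gaussian space. By Ehrhard's inequality [Eh], $t\mapsto\Phi^{-1}(\mathbb P(V\le t))$ is concave. Consequently
$$\mathbb P(V\le t_1)\le q_1<q_2\le\mathbb P(V\le t_2)\quad\Longrightarrow\quad\mathbb P(V\le t_1-t)\le Ce^{-ct^2}\quad(t\ge0),\tag{4.3}$$
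with constants depending only on $q_1$, $q_2$ and $t_2-t_1$.

Set $\mathcal Q_N(f):=\|f\|^2-v_N$. Then $\mathcal Q_N(h_N)=\sum_k(Z_k^2-1)/\mu_k^N\to\mathcal Q(h)$ in $L^2(\Omega)$.

**Lemma 4.3.** *For every $p$, $\ \sup_N\mathbb E\big[1_{\mathcal K_N}(h_N)\,e^{p|\mathcal Q_N(h_N)|}\big]<\infty$.*

*Proof.* By symmetry, assume $s_+<\infty$. Since $\sum|k|^{-4}<\infty$, the modes with $|k|$ large enough contribute a bounded exponential moment of order $2p$. By Hölder's inequality it suffices to treat each remaining mode. We show that, for $e=\pm e_k$, $n>|k|_\infty$ and $N\ge N(n)$,
$$\mathbb P\big(h_N\in\mathcal K_N,\ (h_N,e)>t\big)\le C_ne^{-cn^2t^2},\qquad t\ge0,\tag{4.4}$$
with $c>0$ independent of $n$.

Take the squares $Q_i$ of the previous proof, with $\delta=1/2$, and let $\langle f\rangle_i$ be the average of $f$ over $S_i$. Let $\chi:=1+e/\sqrt2\in[0,2]$, and let $\chi_i$ be its value at the centre of $Q_i$. Then $n^{-2}\sum_i\chi_i=1$. By (4.1),
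$$\max_{S_i}h_N\ge\langle h_N\rangle_i+\Xi_i-\operatorname{osc}_{S_i}\varphi_N,\qquad\Xi_i:=\max_{S_i}h_N^{Q_i}-\langle h_N^{Q_i}\rangle_i.$$
Hence, if $h_N\in\mathcal K_N$,
$$(h_N,e)/\sqrt2=(h_N,\chi)\le L_N^+-m_{N/n}+T_1+T_2+T_3,$$
where $L_N^+-m_{N/n}\le C_n$ and
$$T_1:=(h_N,\chi)-n^{-2}\sum_i\chi_i\langle h_N\rangle_i,\quad T_2:=n^{-2}\sum_i\chi_i\operatorname{osc}_{S_i}\varphi_N,\quad T_3:=n^{-2}\sum_i\chi_i(m_{N/n}-\Xi_i).$$

The term $T_1$ is linear in $h_N$, and it is $C/n$-Lipschitz by Poincaré's inequality on the squares. The interior estimate $\operatorname{osc}_{S_i}\varphi_N\le C\|\nabla_N\varphi_N\|_{L^2(Q_i)}$ shows that $T_2$ is also $C/n$-Lipschitz. Its median is bounded in $N$, because $\varphi_N$ converges in law on $S$. Gaussian concentration therefore gives upper tails $C_ne^{-cn^2t^2}$ for $T_1$ and $T_2$.

The $\Xi_i$ are independent convex functions of Gaussian fields. Theorem 4.1, applied to the unit square with mesh $n/N$, shows that $\Xi_i-m_{N/n}$ is tight for $N\ge N(n)$, uniformly in $n$ and $i$. By (4.3), $\mathbb E\,e^{s(m_{N/n}-\Xi_i)}\le Ce^{Cs^2}$ for $s\ge0$. Chernoff's bound gives $\mathbb P(T_3>t)\le C^{n^2}e^{-cn^2t^2}$, and (4.4) follows. ∎

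Let $\rho_N^s$ be the density with respect to $\gamma_N$ of $\nu_N$ translated by $se_k$, evaluated at $h_N$. Define $\rho^s$ in the same way from $\nu$, $\gamma$ and $h$. We omit the superscript when $s=0$.

**Proposition 4.4.** *The measure $\nu$ is a probability measure. For every $k$ and every $p\in(1,\infty)$:*

*(a) $\rho_N^s$ is bounded in $L^p(\Omega)$ for $|s|\le1$, and $\rho_N^s\to\rho^s$ weakly in $L^p(\Omega)$;*

*(b) $\lim_{s\to0}\limsup_N\|\rho_N^s-\rho_N\|_{L^2(\Omega)}=0$;*

*(c) $(\rho^s-\rho)/s\to b_k(h)\rho$ in $L^2(\Omega)$ as $s\to0$, and $b_k\in L^2(\nu)$.*

*Proof.* By (H4), $\sigma_N\lesssim1/\log N$. Expand $F$ to fourth order at $\bar u_N$; the remainder is $O(|r|^5)$ on all of $[-1,1]$. The Wick powers satisfy $\mathbb E\,(:\!h_N^j\!:,1)^2\le C_j$, by the Hausdorff–Young inequality applied to $(1/\mu_k^N)_k$. Since $h_N$ has mean zero, in $L^1(\Omega)$ we have
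$$\sigma_N(h_N^3,1)\to0,\qquad\sigma_N^2\big[(h_N^4,1)-3v_N^2\big]\to0,\qquad\sigma_N^3(|h_N|^5,1)\to0.$$
For the second limit we used $\sigma_N^2v_N\to0$, and for the third $\sigma_N^3v_N^{5/2}\to0$. Thus there are constants $c_N$ and functions $r_N$ such that
$$\big|U_N-c_N-\tfrac\kappa2\mathcal Q_N\big|\le r_N\ \text{ on }\mathcal K_N,\qquad\mathbb E\,r_N(h_N)\to0.\tag{4.5}$$

The function $V_N:=U_N-c_N+\frac{c_0}2\mathcal Q_N$ is convex. By (4.5) it is tight on the event $h_N\in\mathcal K_N$, whose probability tends to $\mathbb E\Theta(h)>0$. By (4.3), $e^{-V_N(h_N)}$ is bounded in every $L^p$. By Lemma 4.3, so is $e^{c_N-U_N(h_N)}$.

Together with (4.5) and Proposition 4.2, this gives $e^{c_N-U_N(h_N)}\to e^{-\kappa\mathcal Q(h)/2}\Theta(h)$ weakly in $L^p$. In particular $\nu$ is well defined, and (a) holds for $s=0$. The general case follows from the Cameron–Martin formula.

For (b), note that $1_{\mathcal K_N}(h_N)=1_{\mathcal K_N}(h_N-se_k)$ unless an extremum of $h_N$ is within $\sqrt2|s|$ of the corresponding wall. The limiting probability of this event vanishes as $s\to0$, because the limit law of the maximum is continuous. Estimate (4.5) applies both at $h_N$ and at $h_N-se_k$. So $\rho_N^s-\rho_N\to0$ in probability as $N\to\infty$ and then $s\to0$, and the $L^4$ bound gives (b).

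For (c), differentiate
$$\rho^s\propto\exp\Big(s\mu_k\hat h_k-\tfrac{s^2}2\mu_k-\tfrac\kappa2\mathcal Q(h-se_k)\Big)\,\Theta(h-se_k).$$
For small $s$ we have $\Theta(h-se_k)\le\Theta(h)^{1/2}$. Lemma 4.3 and Proposition 4.2 give $\mathbb E[\Theta(h)e^{p|\mathcal Q(h)|}]<\infty$ for all $p$. Dominated convergence therefore applies, and the same bounds give $b_k\in L^2(\nu)$. ∎

Part (c) is the integration by parts formula announced in Section 2. Part (a) and the convergence $h_N\to h$ show that $\nu_N\to\nu$ weakly on $H^{-1}$.

### 4.4. Convergence of the Dirichlet forms

**Lemma 4.5.** *Let $Y_N:\mathcal K_N\to\mathbb R$ be uniformly Lipschitz for $\|\cdot\|_*$, with $\int Y_N\,d\nu_N$ bounded. Along a subsequence there is $Y\in\operatorname{Dom}(\mathcal E)$ such that, for all $G\in\mathcal C$,*
$$\int GY_N\,d\nu_N\to\int GY\,d\nu,\qquad\int Y_N^2\,d\nu_N\to\int Y^2\,d\nu,\qquad\mathcal E_N(G,Y_N)\to\mathcal E(G,Y).$$
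*Moreover, $\mathcal E(Y)\le\liminf\mathcal E_N(Y_N)$.*

*Proof.* Extend $Y_N$ to $H_N$ with the same Lipschitz constant, so that $|\mathsf D_NY_N|\le C$. Since $A_k^N\ge c>0$, the function $Y_N(h_N)$ of the variables $Z_k$ satisfies $\sum_k\mu_k^N|\partial_{Z_k}Y_N|^2\le C$.

By Gaussian concentration and Proposition 4.4(a), $Y_N(h_N)$ is bounded in every $L^p$. By the Gaussian Poincaré inequality, it is within $C/n$ in $L^2$ of its conditional expectation given $(Z_k)_{|k|\le n}$. These conditional expectations are uniformly Lipschitz in finitely many variables. Hence a subsequence of $Y_N(h_N)$ converges in every $L^p$ to some $Y(h)$, with $|\mathsf DY|\le C$.

The mollified conditional expectations of $Y$ belong to $\mathcal C$, have bounded energy, and converge to $Y$ in $L^2(\nu)$. Thus $Y\in\operatorname{Dom}(\mathcal E)$. The first two limits follow from Proposition 4.4(a).

Let $G\in\mathcal C$ and $\Psi_N:=Y_N\,\partial_kG$. Then $\partial_k\Psi_N(h_N)$ is bounded in $L^2(\Omega)$, and
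$$\mathbb E\Big[\Psi_N(h_N)\frac{\rho_N^\delta-\rho_N}\delta\Big]=\frac1\delta\int_0^\delta\mathbb E\big[\partial_k\Psi_N(h_N)\,\rho_N^s\big]\,ds.$$
Let $N\to\infty$ and then $\delta\to0$. By Proposition 4.4(a) and (c), the left side tends to $\int Y\,\partial_kG\;b_k\,d\nu$. By (b), the right side differs from $\int\partial_k\Psi_N\,d\nu_N$ by a vanishing amount. Therefore
$$\int\partial_kG\,\partial_kY_N\,d\nu_N\to\int Y\,(b_k\partial_kG-\partial_k^2G)\,d\nu.$$
Multiplying by $A_k^N$ and summing over the finitely many relevant $k$ gives $\mathcal E_N(G,Y_N)\to-\int Y\mathcal LG\,d\nu=\mathcal E(G,Y)$.

Finally, $2\mathcal E(G,Y)-\mathcal E(G)=\lim\,[2\mathcal E_N(G,Y_N)-\mathcal E_N(G)]\le\liminf\mathcal E_N(Y_N)$. Let $G\to Y$ in $\operatorname{Dom}(\mathcal E)$ to conclude. ∎

## 5. Well-posedness and convergence in the critical window

In Sections 5.1–5.3, $\phi_N$ is stationary with marginal $\nu_N$.

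### 5.1. Replacing the reflection

**Lemma 5.1.** *For $G,\Psi\in\mathcal C$ and $t\le T$,*
$$\limsup_N\mathbb E\Big|G(\phi_N(t))-G(\phi_N(0))+\int_0^t\Psi(\phi_N)\,dr-\sqrt2\int_0^t\mathsf D_NG(\phi_N)\,dW\Big|^2\le C_T\|\Psi+\mathcal LG\|^2_{\mathcal E'}.$$

*Proof.* Let $q:=1+c_0^2$ and $Y_N:=(q-\mathcal L_N)^{-1}(\Psi+qG)-G$. By (2.4), the $Y_N$ are uniformly Lipschitz for $\|\cdot\|_*$. Also $\int Y_N\,d\nu_N=q^{-1}\int\Psi\,d\nu_N$ is bounded.

Testing the resolvent equation with $Y_N$ gives
$$X_N:=\mathcal E_N(Y_N)+q\int Y_N^2\,d\nu_N=\int\Psi Y_N\,d\nu_N-\mathcal E_N(G,Y_N).$$
By Lemma 4.5, along any convergent subsequence $X_N$ tends to
$$X=\int(\Psi+\mathcal LG)Y\,d\nu\le\|\Psi+\mathcal LG\|_{\mathcal E'}\,X^{1/2}.$$
Hence $\limsup X_N\le\|\Psi+\mathcal LG\|_{\mathcal E'}^2$.

The function $Y_N+G$ belongs to $\operatorname{Dom}(\mathcal L_N)$, and $\mathcal L_N(Y_N+G)=qY_N-\Psi$. By its Fukushima decomposition [FOT], the expression in the statement equals
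$$Y_N(\phi_N(0))-Y_N(\phi_N(t))+q\int_0^tY_N(\phi_N)\,dr+\sqrt2\int_0^t\mathsf D_NY_N(\phi_N)\,dW.$$
Its second moment is at most $C_TX_N$. ∎

### 5.2. Existence

By reversibility, an increment of the $k$-th coefficient of $\phi_N$ is half the sum of a forward and a backward Brownian increment. This is the Lyons–Zheng decomposition [FOT], and both increments have variance $2A_k^N|t-s|$. By Proposition 4.4(a), the coefficient itself has $L^p$ norm at most $C_p/|k|$.

The $L^p$ norm of its increment is therefore at most $C_p\min\{|k||t-s|^{1/2},|k|^{-1}\}$. This is bounded by $C_p|k|^{-3/4}|t-s|^{1/16}$. Summing over $k$ gives
$$\big\|\phi_N(t)-\phi_N(s)\big\|_{L^p(\Omega;H^{-1/2})}\le C_p|t-s|^{1/16}.$$
So $(\phi_N)$ is tight in $C([0,T];H^{-1})$.

Let $(\phi,W)$ be a limit point of $(\phi_N,W)$. Then $W$ is a Wiener process in the joint filtration, and each $\phi(t)$ has law $\nu$. Lemma 5.1 with $G=0$ gives (E2) for $\Psi\in\mathcal C$, and by density for all $\Psi\in L^2(\nu)$. With $G(\phi)=\hat\phi_k$ it gives
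$$\mathbb E\Big|\hat\phi_k(t)-\hat\phi_k(0)+\int_0^t\Psi(\phi)\,dr-\sqrt{2A_k}\,W_k(t)\Big|^2\le C_T\|\Psi-A_kb_k\|_{\mathcal E'}^2.$$
Letting $\Psi\to A_kb_k$ in $L^2(\nu)$ gives (E3). Thus every limit point is a stationary energy solution.

### 5.3. Uniqueness and strong solutions

Let $\phi$ be any energy solution. Itô's formula holds for $G\in\mathcal C$ by (E3). Given $Y\in\operatorname{Dom}(\mathcal L)$, choose $G_n\in\mathcal C$ converging to $Y$ in $\operatorname{Dom}(\mathcal E)$. Then $\|\mathcal LG_n-\mathcal LY\|_{\mathcal E'}\to0$, so (E1) and (E2) give
$$dY(\phi)=\mathcal LY(\phi)\,dt+\sqrt2\,\mathsf DY(\phi)\,dW.$$
For $\Psi\in\operatorname{Dom}(\mathcal L^2)$, apply this to $P_{t-r}\Psi$ along partitions of $[s,t]$ with vanishing mesh. With $\mathsf Q_r:=\sqrt2\,\mathsf DP_r$, we obtain
$$\Psi(\phi(t))=P_{t-s}\Psi(\phi(s))+\int_s^t(\mathsf Q_{t-r}\Psi)(\phi(r))\,dW(r).\tag{5.1}$$
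Since $\int_0^t\|\mathsf Q_r\Psi\|^2_{L^2(\nu)}dr=\|\Psi\|^2_{L^2(\nu)}-\|P_t\Psi\|^2_{L^2(\nu)}$, formula (5.1) extends to all $\Psi\in L^2(\nu)$. In particular $\phi$ is Markov with semigroup $P_t$.

Fix $\Psi\in\mathcal C$ and iterate (5.1) from $s=0$. This gives $\Psi(\phi(t))=\sum_{j<n}I_j+\mathcal R_n$, where
$$I_j=\int_{0<r_1<\dots<r_j<t}\big(P_{r_1}\mathsf Q_{r_2-r_1}\cdots\mathsf Q_{t-r_j}\Psi\big)(\phi(0))\,dW(r_1)\cdots dW(r_j).$$
The remainder $\mathcal R_n$ is the $n$-fold integral of $(\mathsf Q_{r_2-r_1}\cdots\mathsf Q_{t-r_n}\Psi)(\phi(r_1))$.

Let $\varrho_n$ be the value of $\mathbb E\mathcal R_n^2$ for a stationary solution. It depends only on $P_t$, $\Psi$ and $t$, and it decreases to a limit $\varrho_\infty$. For a general solution, (E1) gives $\mathbb E\mathcal R_n^2\le C\varrho_n$. We claim that $\varrho_\infty=0$.

Fix $\theta\in(0,1)$, and put $W':=\theta W+\sqrt{1-\theta^2}\,W''$ with $W''$ an independent copy of $W$. Let $\phi_N'$ be driven by $W'$ and start from $\phi_N(0)$. By (2.4), $\Psi(\phi_N(t))$ is Lipschitz along the Cameron–Martin directions of the noise, uniformly in $N$. Its Wiener chaos expansion then gives
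$$\mathbb E|\Psi(\phi_N(t))-\Psi(\phi_N'(t))|^2\le C(1-\theta).$$

Take a joint limit point $(\phi,\phi',W,W')$. Both $\phi$ and $\phi'$ are stationary energy solutions in the joint filtration, they have the same initial datum, and the last bound persists. Itô's isometry gives
$$\mathbb E\big[\Psi(\phi(t))\Psi(\phi'(t))\big]\le\sum_{j<n}\theta^j\,\mathbb EI_j^2+\theta^n\varrho_n\le\|\Psi\|_{L^2(\nu)}^2-\varrho_n+\theta^n\varrho_n.$$
Letting $n\to\infty$ yields $2\varrho_\infty\le C(1-\theta)$. Letting $\theta\to1$ proves the claim.

Hence $\Psi(\phi(t))=\sum_jI_j$ for every energy solution. By continuity of the paths, there is a measurable nonanticipating map $\mathcal S$ such that every energy solution equals $\mathcal S(\phi(0),W)$.

Conversely, let $\phi_0$ have law at most $C\nu$. The law of $(\mathcal S(\phi_0,W),W)$ is at most $C$ times that of the stationary solution, so (E1)–(E3) hold. This proves Theorem 2.4.

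### 5.4. Convergence

In case (i) of Theorem 2.5, the law of $(\phi_N,W)$ is at most $C$ times the stationary one. The sequence is therefore tight, and its limit points are energy solutions. Thus $(\phi_N,\phi_0,W)$ converges in law to $(\mathcal S(\phi_0,W),\phi_0,W)$. Since the limit is a function of $(\phi_0,W)$, the convergence holds in probability. This proves (i).

Every $\phi_0$ with law at most $C\nu$ is the limit of data as in (i). To see this, couple $y_N\sim\nu_N$ and $y\sim\nu$ so that $y_N\to y$ almost surely. Then draw $\phi_N(0)$ from the conditional law of $y_N$ given $y=\phi_0$.

In case (ii), $\|\cdot\|_*$ is uniformly equivalent to the $H^{-1}$ norm. The measure $\nu$ has full support, being equivalent to $\gamma$. Let $y^\delta$ have the law $\nu$ conditioned on the ball of radius $\delta$ around $\phi_0$, and approximate it by lattice data as above.

By (i), the corresponding solutions converge to $\mathcal S(y^\delta,W)$. By (2.4), they stay within $C\delta+o(1)$ of $\phi_N$. Hence $\phi_N$ converges in probability to $\lim_{\delta\to0}\mathcal S(y^\delta,W)$, and (2.4) gives the Lipschitz dependence on $\phi_0$.

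The contraction (2.4) implies Wang's Harnack inequality [Wa] for the semigroup $P^N_\tau$ of $\phi_N$:
$$(P_\tau^N\Psi(x))^2\le e^{C_\tau\|x-y\|_*^2}\,P_\tau^N\Psi^2(y),$$
where $C_\tau$ depends only on $\tau$ and $c_0$. Take $x=\phi_N(0)$, and integrate in $y$ against $\nu_N$ over the unit ball around $\phi_0$. The $\nu_N$-measure of this ball is bounded below for large $N$. It follows that the law of $\phi_N(\tau)$ has a density bounded in $L^2(\nu_N)$.

By the Markov property, the law of $(\phi_N,W-W(\tau))$ on $[\tau,T]$ has a density bounded in $L^2$ with respect to the stationary one. The limit is therefore absolutely continuous with respect to the stationary energy solution, and it satisfies (2.7) on $[\tau,T]$. This completes the proof of Theorem 2.5. ∎

### 5.5. Vanishing viscosity

The measures $\nu_N$ and $\nu$ do not depend on the viscosity. Choose lattice data converging to $\phi_0$ as in Section 5.4, and let $\varepsilon_j\searrow0$.

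By Theorem 2.5(i), we can pick $N_j\nearrow\infty$ so that the lattice solution with parameters $(N_j,\varepsilon_j)$ is within $1/j$, in the metric of convergence in probability, of the energy solution with viscosity $\varepsilon_j$. By the same theorem with $\varepsilon=0$, these lattice solutions converge to the energy solution of the pure equation. This proves Corollary 2.6. ∎
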